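# Unconditional global well-posedness of the KP-I equation on the torus in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KP-I equation is globally well-posed in the energy space on every rectangular torus, for data of any size. Uniqueness holds among all weak solutions that are bounded in the energy space. The proof localizes $x$-frequency $N$ to time intervals of length $1/N$, where the Euclidean Strichartz estimate holds without loss. The known logarithmic divergence in the energy estimate is bounded by $\sqrt{\log N}$ and overcome by an argument of Yudovich type.

## 1. Introduction

Fix $\lambda>0$ and let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)\times(\mathbb R/2\pi\lambda\mathbb Z)$, with normalized measure. We study real solutions of the KP-I equation
$$\partial_tu+\partial_x^3u-\partial_x^{-1}\partial_y^2u+\tfrac12\partial_x(u^2)=0. \tag{1.1}$$
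By scaling, this covers all rectangular tori. Write $\|\cdot\|$ for the $L^2(\mathbb T^2)$ norm, and set
$$\Lambda=(\mathbb Z\setminus\{0\})\times\lambda^{-1}\mathbb Z,\qquad m(k)^2=\xi^2+\eta^2/\xi^2\quad\text{for }k=(\xi,\eta)\in\Lambda .$$
Let $L^2_0$ be the space of $L^2$ functions with spectrum in $\Lambda$. The *energy space* $E$ consists of the real $f\in L^2_0$ with
$$\|f\|_E^2=\|\partial_xf\|^2+\|\partial_x^{-1}\partial_yf\|^2=\sum_{k\in\Lambda} m(k)^2|\hat f(k)|^2<\infty .$$
The mass $\|u\|^2$ and the energy $H(u)=\frac12\|u\|_E^2-\frac16\int u^3$ are formally conserved.

A *weak solution* on an interval $J$ is a function $u\in L^\infty(J;E)$ that satisfies (1.1) in the sense of distributions. It has a representative in $C(J;L^2)$ (see Section 2), which we always use.

### Previous results

Bourgain [1] proved global well-posedness of KP-II in $L^2(\mathbb T^2)$. For KP-I, global well-posedness in the energy space is due to Ionescu, Kenig and Tataru [7] on $\mathbb R^2$, and to Robert [11] on $\mathbb R\times\mathbb T$. Guo and Molinet [5] made the result on $\mathbb R^2$ unconditional.

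On $\mathbb T^2$, the best established results known to me are the following.

* Ionescu and Kenig [6] proved global well-posedness in the second energy space, where $\partial_x^2u$ and $\partial_x^{-2}\partial_y^2u$ belong to $L^2$.
* Zhang [15] proved local well-posedness in a Besov space $B^1_{2,1}$ strictly contained in $E$.

Global well-posedness in $E$ was announced in Zhang's 2012 preprint [16]. The published paper [15] proves the local Besov result instead, and a logarithmic divergence obstructs its extension to $E$. Robert [11, §1.2] calls overcoming this divergence "an important open problem". The Besov theorem is still the result quoted in [10] in 2026. No result of [15] or [16] is used below.

### The new result

**Theorem.** Let $\lambda>0$ and $u_0\in E$.

**(a) Existence.** Equation (1.1) has a solution $u\in C(\mathbb R;E)\cap L^\infty(\mathbb R;E)$ with $u(0)=u_0$. It conserves mass and energy.

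**(b) Unconditional uniqueness.** Every weak solution on an interval $J\ni0$ with initial value $u_0$ equals $u$ on $J$.

**(c) Continuous dependence.** For each $T>0$, the map $u_0\mapsto u$ is continuous from $E$ to $C([-T,T];E)$.

**(d) Almost Lipschitz stability.** Let $u,v$ be the solutions with data $u_0,v_0$, where $\|u_0\|_E,\|v_0\|_E\le R$ and $d=\|u_0-v_0\|>0$. Then, with $C=C(\lambda,R)$,
$$\|u(t)-v(t)\|\le C\,d\,\exp\Big(C|t|\sqrt{\log(2+1/d)}\Big)\qquad(t\in\mathbb R).$$

**(e) Persistence of regularity.** If $s>1$ and $|D_x|^su_0\in L^2$, then $|D_x|^su\in C(\mathbb R;L^2)$ and $\||D_x|^su(t)\|\le Ce^{Ct^2}$. Here $C$ depends on $\lambda$, $s$, $\|u_0\|_E$ and $\||D_x|^su_0\|$.

This settles the problem stated in [11]. Part (b) needs no auxiliary function space and no energy inequality. In particular, every weak solution conserves energy.

### Method

We use the key idea of Schippa's work [12] on the periodic modified Benjamin–Ono equation. On time intervals of length $1/N$, periodic waves of frequency $N$ satisfy Euclidean Strichartz estimates. A bilinear gain $N^{-1/2}$ and Hölder's inequality in time then recover a full derivative in $L^1_tL^2$. Symmetrized energy estimates connect the short intervals. Frequency-dependent time localization itself goes back to [3, 9, 7].

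Two further steps are needed here.

1. We prove a bilinear estimate, (3.3), in which the low-frequency factor is measured exactly in $E$, with no logarithmic loss. It shows that *every* weak solution satisfies the short-time bounds.
2. We keep the divergence in the energy estimate. For frequencies up to $M$ it costs $\sqrt{\log M}$, while higher frequencies have $L^2$ norm $O(1/M)$. Since $M^{-1}e^{Ct\sqrt{\log M}}\to0$, uniqueness follows.

The second step is the mechanism of Yudovich [13], which Burq, Gérard and Tzvetkov [3] combined with short-time estimates for the Schrödinger equation. The proof below is self-contained.

## 2. Preliminaries

The letters $K,M,N$ denote dyadic numbers $\ge1$. Let $P_N$ be the Fourier projection onto $N\le|\xi|<2N$, and put $f_N=P_Nf$. We use the notation $f_{<N}$, $f_{\ge N}$ and
$$f_{\approx N}=f_{N/2}+f_N+f_{2N},\qquad f_{1/2}=0 .$$
Let $L^p_I=L^p(I\times\mathbb T^2)$. The linear group $U(t)$ has symbol $e^{it\omega(k)}$, where
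$$\omega(k)=\xi^3+\eta^2/\xi .$$
Implicit constants may depend on $\lambda$. Comparison with an integral gives
$$\sum_{\eta\in\lambda^{-1}\mathbb Z}m(\xi,\eta)^{-2}=\sum_\eta\frac{\xi^2}{\xi^4+\eta^2}\le1+\pi\lambda\qquad(\xi\neq0). \tag{2.1}$$

**Lemma 2.1.** For $f,g\in E$,
$$\|fg\|\lesssim\|f\|_E\|g\|^{1/2}\|\partial_xg\|^{1/2},\qquad \|f\|_{L^3}\lesssim\|f\|_E^{1/2}\|f\|^{1/2}, \tag{2.2}$$
$$\|P_N(fg)\|\lesssim\|f\|_E\,\min\big(N^{-1/2}\|g\|_E,\ N^{1/2}\|g\|\big). \tag{2.3}$$

*Proof.* Cauchy–Schwarz in $\eta$ and (2.1) give $\|f\|_{L^\infty_yL^2_x}\lesssim\|f\|_E$. Since $g$ has zero mean in $x$, we also have $\|g\|_{L^2_yL^\infty_x}\lesssim\|g\|^{1/2}\|\partial_xg\|^{1/2}$. This proves the first bound in (2.2). The second follows from $\int|f|^3\le\|f^2\|\|f\|$.

For the first bound in (2.3), apply (2.2) to both terms of
$$P_N(fg)=P_N(f\,g_{\ge N/2})+P_N(f_{\approx N}\,g_{<N/2}). \tag{2.4}$$
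For the second, use $\|P_N(fg)\|\lesssim N^{1/2}\|fg\|_{L^2_yL^1_x}\le N^{1/2}\|f\|_{L^\infty_yL^2_x}\|g\|$. ∎

The sets $\{k\in\Lambda:m(k)\le n\}$ are finite. Let $\Pi_n$ be the corresponding Fourier projections, so that $\|(1-\Pi_n)f\|\le\|f\|_E/n$.

Let $u$ be a weak solution with $\|u\|_{L^\infty(J;E)}\le R$. By the equation, each Fourier coefficient of $u$ is Lipschitz in time after modification on a null set. Hence $u\in C(J;L^2)$, and $\|u(t)\|_E\le R$ for every $t\in J$. By (2.3),
$$\partial_t\big(U(-t)u_N\big)=-\tfrac12U(-t)\partial_xP_N(u^2),\qquad \|\partial_xP_N(u^2)\|\lesssim R^2N^{1/2}. \tag{2.5}$$

For a compact interval $I$, let $S(I)$ be the space of $g:I\to L^2_0$ for which $U(-t)g(t)$ is absolutely continuous, with norm
$$\|g\|_{S(I)}=\sup_{t\in I}\|g(t)\|+\int_I\big\|\partial_t\big(U(-t)g(t)\big)\big\|\,dt .$$
These functions may be complex-valued. The norm is monotone in $I$ and subadditive under partitions of $I$. We use this without comment to pass between intervals of comparable length.

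## 3. Estimates on the time scale $1/N$

### Bilinear estimates

**Lemma 3.1.** Let $k=(\xi,\eta)\in\Lambda$, $n=|\xi|$ and $\tau\in\mathbb R$. Let $\mathcal A$ be the set of $k_1\in\Lambda$ such that
$$k_2=k-k_1\in\Lambda,\qquad|\xi_1|\le16n,\qquad|\omega(k_1)+\omega(k_2)-\tau|\le n .$$
Then $\#\mathcal A\lesssim n$ and $\sum_{k_1\in\mathcal A}m(k_1)^{-2}\lesssim1$.

*Proof.* Put $Q=\xi_1\xi_2$ and $\rho=\eta_1-\xi_1\eta/\xi$. Then
$$\omega(k_1)+\omega(k_2)=\omega(k)-\xi\,(3Q-\rho^2/Q).$$
With $D=3Q-(\omega(k)-\tau)/\xi$, the last condition defining $\mathcal A$ reads
$$|\rho^2-QD|\le|Q| .$$
Both $Q$ and $D$ depend only on $\xi_1$. For $c>0$, the set $\{\rho:|\rho^2-b|\le c\}$ consists of at most two intervals of length $O(c/\sqrt{c+|b|})$. So, for fixed $\xi_1$, the number $\nu(\xi_1)$ of admissible $\eta_1$ satisfies
$$\nu(\xi_1)\lesssim1+|Q|^{1/2}(1+|D|)^{-1/2}. \tag{3.1}$$

There are $O(n)$ values of $\xi_1$, and $|Q|\lesssim n^2$. To prove $\#\mathcal A\lesssim n$, it therefore suffices to show
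$$\sum_{\xi_1:\ \nu(\xi_1)>0}(1+|D|)^{-1/2}\lesssim1 .$$
Put $\zeta=\xi_1-\xi/2$, so that $Q=\xi^2/4-\zeta^2$.

On each half-line $\pm\zeta\ge n/4$, the function $D$ is monotone and its consecutive values differ by at least $n$. These $\xi_1$ contribute at most a constant times
$$1+\sum_{1\le j\lesssim n}(jn)^{-1/2}\lesssim1.$$

If $|\zeta|<n/4$, then $Q>0$, so $\nu(\xi_1)>0$ forces $D+1\ge0$. If this occurs at all, we can write $D+1=3(r^2-\zeta^2)$ with $r\ge0$ independent of $\xi_1$. These $\xi_1$ contribute at most a constant times
$$\sum_{|\zeta|\le r}(1+r^2-\zeta^2)^{-1/2}\le2+\int_{-r}^r\frac{d\zeta}{\sqrt{r^2-\zeta^2}}\le2+\pi .$$
This proves the first claim.

In the weighted sum, the points with $|\xi_1|>n/4$ contribute $O(n^{-2}\#\mathcal A)=O(1)$. The values $|\xi_1|\le n/4$ lie on one of the two half-lines above. At most three of them have $|D|\le n$, and each of these contributes $O(1)$ by (2.1). For the others, $|Q|\le2n|\xi_1|$ and (3.1) give $\nu(\xi_1)\lesssim|\xi_1|^{1/2}$. Their contribution is $\lesssim\sum_{\xi_1\ne0}|\xi_1|^{-3/2}\lesssim1$. ∎

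**Lemma 3.2.** Let $|I|\le1/N$, $f,g\in S(I)$ and $h\in E$. Assume $f=f_{<16N}$ and $h=h_{<16N}$. Then
$$\|P_N(fg)\|_{L^2_I}\lesssim\|f\|_{S(I)}\|g\|_{S(I)}, \tag{3.2}$$
$$\|P_N(U(t)h\cdot g)\|_{L^2_I}\lesssim N^{-1/2}\|h\|_E\|g\|_{S(I)}, \tag{3.3}$$
$$\|g_N\|_{L^4_I}\lesssim\|g_N\|_{S(I)}. \tag{3.4}$$

*Proof.* Let $t_0=\min I$ and $G(t)=U(-t)g(t)$. Then
$$g(t)=U(t)G(t_0)+\int_I\mathbf 1_{t'<t}\,U(t)G'(t')\,dt',$$
and similarly for $f$. By Minkowski's inequality and density, it suffices to prove (3.2) and (3.3) for free waves whose data are trigonometric polynomials.

Choose an integrable $\psi\ge0$ with $\psi\ge1$ on $[-1,1]$ and $\operatorname{supp}\hat\psi\subset[-1,1]$. Majorizing $\mathbf 1_I$ by $\psi(N(t-t_0))$ and expanding the square gives, for real $\tau_j$,
$$\int_I\Big|\sum_jc_je^{it\tau_j}\Big|^2dt\lesssim\frac1N\sum_{l\in\mathbb Z}\Big(\sum_{j:\ lN\le\tau_j<(l+1)N}|c_j|\Big)^2 .$$
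Apply this to the $k$-th Fourier coefficient of the product, where $N\le|\xi|<2N$. The index is $k_1$, and the frequencies are $\omega(k_1)+\omega(k-k_1)$. Each inner sum runs over a subset of a set $\mathcal A$ from Lemma 3.1.

Now use Cauchy–Schwarz in the inner sum, and then sum over $l$ and $k$. The bound $\#\mathcal A\lesssim N$ gives (3.2). The bound $\sum_{\mathcal A}m^{-2}\lesssim1$ gives (3.3).

For (3.4), split $g_N=g^++g^-$ according to the sign of $\xi$. Then $(g^\pm)^2=P_{2N}\big((g^\pm)^2\big)$, and (3.2) applies on each half of $I$. ∎

Estimate (3.4) is the $L^4$ Strichartz estimate for KP on $\mathbb R^2$, recovered on the torus for times $1/N$.

### A trilinear estimate

Let $\Gamma=\{(k_1,k_2,k_3)\in\Lambda^3:k_1+k_2+k_3=0\}$ and $\Omega=\omega(k_1)+\omega(k_2)+\omega(k_3)$.

The next lemma is of Loomis–Whitney type. Related estimates appear in [7, Lemma 5.1], [15, Lemma 3.1] and [8]. Our proof uses the classical parametrization of the KP-I resonances; see [14].

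**Lemma 3.3.** Let $g_j=P_{N_j}g_j\in S(I)$ for $j=1,2,3$. Let $N=\max_jN_j$ and $|I|\lesssim1/N$. Then
$$\sum_\Gamma\Big|\int_I\prod_{j=1}^3\hat g_j(t,k_j)\,dt\Big|\lesssim\frac1N\prod_{j=1}^3\|g_j\|_{S(I)}. \tag{3.5}$$

*Proof.* **Reduction.** Put $G_j(t,k)=e^{-it\omega(k)}\hat g_j(t,k)$ and
$$f_j(k)=|G_j(\min I,k)|+\int_I|\partial_tG_j(t,k)|\,dt .$$
Then $f_j(k)$ bounds both the supremum and the variation of $G_j(\cdot,k)$. By Minkowski's inequality, $\|f_j\|_{\ell^2}\le\|g_j\|_{S(I)}$. Estimating directly, or integrating by parts once, we get
$$\Big|\int_Ie^{it\Omega}\prod_jG_j(t,k_j)\,dt\Big|\lesssim\frac{f_1(k_1)f_2(k_2)f_3(k_3)}{N+|\Omega|}.$$
By summation over dyadic $L\ge1$, it suffices to prove
$$\sum_{\Gamma,\ |\Omega|\le LN}f_1(k_1)f_2(k_2)f_3(k_3)\lesssim L^{3/4}\prod_j\|f_j\|_{\ell^2}. \tag{3.6}$$
By symmetry, assume that $K=N_1$ is the smallest frequency. Then $N_2\sim N_3\sim N$, or the sum is empty.

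**Coordinates.** On $\Gamma$, the quantity $\Delta=\eta_1\xi_2-\eta_2\xi_1$ is invariant under cyclic permutations. With $\theta=\Delta/(\sqrt3\,\xi_1\xi_2\xi_3)$, we have
$$\Omega=3\xi_1\xi_2\xi_3(1-\theta^2).$$
It suffices to fix $\sigma\in\{1,-1\}$ and treat the triples with $\sigma\theta\ge0$. For these,
$$|\sigma\theta-1|\le|1-\theta^2|\lesssim L/(KN).$$
Define
$$p(k)=\frac{\sigma\eta}{\sqrt3\,\xi}+\xi,\qquad q(k)=\frac{\sigma\eta}{\sqrt3\,\xi}-\xi .$$
Then $p(k_1)-q(k_2)=(\sigma\theta-1)\xi_3$, and the cyclic permutations of this identity also hold. With $h=L/K$, it follows that
$$|p(k_1)-q(k_2)|+|p(k_2)-q(k_3)|+|p(k_3)-q(k_1)|\lesssim h. \tag{3.7}$$

**Summation over cells.** For $a,b\in\mathbb Z$, let
$$\mathcal Q_{a,b}=\{k\in\Lambda:\ ah\le p(k)<(a+1)h,\ \ bh\le q(k)<(b+1)h\},$$
and let $F_j(a,b)$ be the $\ell^2$ norm of $f_j$ on $\mathcal Q_{a,b}$.

We count the points of a cell with $K\le|\xi|<2K$. Since $\xi=(p-q)/2$, the number of possible $\xi$ is
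$$\lesssim\min(K,1+L/K)\lesssim L^{1/2}.$$
For each such $\xi$, the variable $\eta$ lies in an interval of length $O(Kh)=O(L)$. So the cell contains $O(L^{3/2})$ such points, and the $\ell^1$ norm of $f_1$ on it is $\lesssim L^{3/4}F_1(a,b)$.

Apply Young's inequality on each triple of cells. By (3.7), the part of (3.6) under consideration is at most a constant times
$$L^{3/4}\sum_{|r_1|,|r_2|,|r_3|\lesssim1}\ \sum_{a,b,c}F_1(a,b)\,F_2(c,a+r_1)\,F_3(b+r_2,c+r_3).$$
The inner sum is the trace of a product of three matrices. It is bounded by the product of their Hilbert–Schmidt norms, which is $\prod_j\|f_j\|_{\ell^2}$. ∎

## 4. Short-time bounds for arbitrary weak solutions

In Sections 4–6, $u$ and $v$ are weak solutions on a compact interval $J$, both bounded by $R$ in $E$. Put $w=u-v$ and $z=(u+v)/2$, so that
$$\partial_t\big(U(-t)w_N\big)=-U(-t)\partial_xP_N(zw). \tag{4.1}$$
Fix $s\ge1$; only part (e) of the Theorem needs $s>1$. Constants may now depend on $\lambda$, $R$ and $s$, but not on $J$.

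All intervals $I$ are contained in $J$. For $0<\delta\le1$, define
$$\alpha_N(g)=\sup_{t\in J}\|g_N(t)\|,\qquad\beta_N^\delta(g)=\sup_{|I|\le\delta/N}\|g_N\|_{S(I)},\qquad\beta_N=\beta_N^1 .$$
Then $\alpha_N\le\beta_N^\delta\le\beta_N\le\lceil1/\delta\rceil\beta^\delta_N$ and $\alpha_N(u)\le R/N$. By Cauchy–Schwarz,
$$B_N(u):=1+\sup_{t\in J}\sum_{K\le N}K\|u_K(t)\|\lesssim\sqrt{\log2N}. \tag{4.2}$$

A *weight* is a positive sequence with $\gamma_N\le\gamma_{2N}\le2^s\gamma_N$. For a nonnegative sequence $(a_N)$, put
$$\tilde a_N=\sum_{M\ge N/8}(N/M)^{1/2}a_M .$$
Young's inequality gives, uniformly over all weights,
$$\|\gamma\tilde a\|_{\ell^2}\lesssim\|\gamma a\|_{\ell^2}. \tag{4.3}$$

**Proposition 4.1.**

1. $\beta_N(u)\lesssim1/N$.
2. If $|I|\le1/N$, then $\sum_{K\le16N}K\|u_K\|_{S(I)}\lesssim B_N(u)$.
3. $\|\gamma\beta(u)\|_{\ell^2}\lesssim\|\gamma\alpha(u)\|_{\ell^2}$ for every weight for which the left side is finite.
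4. $\|\beta(w)\|_{\ell^2}\lesssim\|\alpha(w)\|_{\ell^2}$.

*Proof.* From (2.5) we have the preliminary bound
$$\beta_N(u)\lesssim N^{-1/2}. \tag{4.4}$$
Let $|I|\le\delta/N$. Until $\delta$ is chosen, constants are independent of it.

**Product estimates.** Let $K\le16N$ and $t_0\in I$. Write $u_{<K}=U(t-t_0)u_{<K}(t_0)+r$. By (2.5), $\|r\|_{S(I)}\lesssim|I|N^{1/2}\le N^{-1/2}$. Apply (3.3) to the free wave and (3.2) to $r$. This gives
$$\|P_N(u_{<K}\,g)\|_{L^2_I}\lesssim N^{-1/2}\|g\|_{S(I)}. \tag{4.5}$$

Now let $g\in\{u,w\}$ and consider $P_N(ug_M)$ for $M\ge N/2$.

* If $M\le4N$, we may replace $u$ by $u_{<16N}$ and use (4.5).
* If $M\ge8N$, we may replace $u$ by $u_{\approx M}$. Split $I$ into $M/N$ intervals of length at most $\delta/M$, and use Hölder's inequality and (3.4) on each. Summing the squares costs a factor $(M/N)^{1/2}$.

We obtain
$$N^{1/2}\|P_N(u\,g_{\ge N/2})\|_{L^2_I}\lesssim\sum_{M\ge N/2}\kappa_{N,M}\,\beta_M^\delta(g), \tag{4.6}$$
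where
$$\kappa_{N,M}=1\quad(M\le4N),\qquad\kappa_{N,M}=M^{1/2}\sum_{M/2\le M'\le2M}\beta_{M'}(u)\quad(M\ge8N).$$
For the product $u^2$, the second term in (2.4) is also controlled by (4.5). Hence
$$N^{1/2}\|P_N(u^2)\|_{L^2_I}\lesssim\sum_{M\ge N/2}\kappa_{N,M}\,\beta_M^\delta(u). \tag{4.7}$$
Hölder's inequality in time recovers the derivative:
$$\int_I\|\partial_xP_NF\|\,dt\le2\delta^{1/2}N^{1/2}\|P_NF\|_{L^2_I}. \tag{4.8}$$
Combining (2.5), (4.7) and (4.8), we get
$$\beta_N^\delta(u)\le\alpha_N(u)+C\delta^{1/2}\sum_{M\ge N/2}\kappa_{N,M}\,\beta^\delta_M(u). \tag{4.9}$$

**Proof of 1.** By (4.4), $\kappa_{N,M}\lesssim1$. For $A\ge1$, put $\psi_N=\min(N,\sqrt{AN})$ and $Y=\sup_N\psi_N\beta_N^\delta(u)$. Then $Y<\infty$ by (4.4), and $\sum_{M\ge N/2}\psi_M^{-1}\lesssim\psi_N^{-1}$ uniformly in $A$. So (4.9) gives $Y\le R+C\delta^{1/2}Y$.

Fix $\delta$ small, independently of $A$, to get $Y\le2R$. Letting $A\to\infty$ proves 1. In particular, we now know that
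$$\kappa_{N,M}\lesssim(N/M)^{1/2}, \tag{4.10}$$
and we may choose $\delta$ afresh in each of the remaining parts.

**Proof of 2.** By 1 and (4.7) with $\delta=1$, we have $\|P_K(u^2)\|_{L^2_I}\lesssim K^{-3/2}$ whenever $|I|\le1/K$. So for $K\le N$, $|I|\le1/N$ and a fixed $t_0\in I$,
$$K\|u_K\|_{S(I)}\le K\|u_K(t_0)\|+C(K/N)^{1/2}.$$
Sum over $K\le N$. The four remaining terms are $O(1)$ by 1.

**Proof of 3.** By (4.9) and (4.10), $\beta_N^\delta(u)\le\alpha_N(u)+C\delta^{1/2}\tilde\beta_N^\delta(u)$. Apply (4.3) and take $\delta$ small.

**Proof of 4.** Decompose $P_N(zw)$ by (2.4). The first term is controlled by (4.6) and (4.10), applied to both $u$ and $v$. For the second, (3.2) and 1 give
$$\|P_N(z_{\approx N}\,w_{<N/2})\|_{L^2_I}\lesssim N^{-1}\sum_{K\le N}\beta_K^\delta(w).$$
By (4.1) and (4.8),
$$\beta_N^\delta(w)\le\alpha_N(w)+C\delta^{1/2}\Big(\tilde\beta^\delta_N(w)+N^{-1/2}\sqrt{\log2N}\,\|\beta^\delta(w)\|_{\ell^2}\Big).$$
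The norm $\|\beta^\delta(w)\|_{\ell^2}$ is finite by 1. Take $\ell^2$ norms over dyadic $N$ and choose $\delta$ small. ∎

## 5. Energy estimates

Put $T_N=|J|+1/N$.

**Proposition 5.1.** For every $t_0\in J$ and every $N$,
$$\alpha_N(u)^2\lesssim\|u_{\approx N}(t_0)\|^2+T_NB_N(u)\,\tilde\beta_N(u)^2, \tag{5.1}$$
$$\alpha_N(w)^2\lesssim\|w_{\approx N}(t_0)\|^2+T_N\sqrt{\log2N}\;\tilde\beta_N(w)\Big(\tilde\beta_N(w)+N\tilde\beta_N(z)\,\|\beta(w)\|_{\ell^2}\Big). \tag{5.2}$$

*Proof.* Choose a smooth even function $0\le\chi\le1$, supported in $\{1/2<|\xi|<4\}$ and equal to $1$ on $\{1\le|\xi|\le2\}$. Set
$$e(t)=\sum_k\chi(\xi/N)|\hat w(t,k)|^2,\qquad b(\xi)=\xi\chi(\xi/N).$$
Then $\|w_N(t)\|^2\le e(t)\le\|w_{\approx N}(t)\|^2$. Since $w$ is real, (4.1) and symmetrization in $k_2,k_3$ give
$$e(t)-e(t_0)=\operatorname{Re}\sum_\Gamma i\mu\int_{t_0}^t\hat z(k_1)\hat w(k_2)\hat w(k_3)\,dt',\qquad\mu=b(\xi_2)+b(\xi_3). \tag{5.3}$$
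The sum and the integral converge absolutely, by (2.2) applied to the functions with Fourier coefficients $|\hat z|$ and $|\hat w|$.

The function $b$ is odd, bounded by $4N$, and Lipschitz uniformly in $N$. Hence
$$|\mu|\lesssim\min(|\xi_1|,N).$$

Decompose (5.3) into blocks $N_j\le|\xi_j|<2N_j$, and take the absolute value of each summand. By symmetry and the support of $b$, we may assume $N/2\le N_3\le2N$. There are three cases.

**Case 1: $N/8\le N_2\le8N$.** Here $N_1\le16N$. Partition the time interval into at most $NT_N$ intervals $I$ of length at most $1/N$, using the same partition for all these blocks. By (3.5) and $|\mu|\lesssim N_1$, their total is
$$\lesssim T_N\,\tilde\beta_N(w)^2\,\sup_I\sum_{N_1\le16N}N_1\|z_{N_1}\|_{S(I)}\lesssim T_N\big(B_N(u)+B_N(v)\big)\tilde\beta_N(w)^2 .$$
The last step is Proposition 4.1(2).

**Case 2: $N_2>8N$.** Here $N_1\sim N_2$, so $\beta_{N_1}(z)\lesssim1/N_2$. Use at most $N_2T_N$ intervals of length at most $1/N_2$. By (3.5) and $|\mu|\lesssim N$, the total is
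$$\lesssim T_N\,\tilde\beta_N(w)\sum_{N_2>8N}\frac N{N_2}\,\beta_{N_2}(w)\lesssim T_N\,\tilde\beta_N(w)^2 .$$

**Case 3: $N_2<N/8$.** Here $N/4\le N_1\le4N$. With the partition of Case 1, the total is
$$\lesssim T_N\,N\tilde\beta_N(z)\,\tilde\beta_N(w)\sum_{N_2\le N}\beta_{N_2}(w).$$
The last sum is $\lesssim\sqrt{\log2N}\,\|\beta(w)\|_{\ell^2}$. Together with (4.2), the three cases prove (5.2).

For (5.1), take $v=0$, so that $w=u$ and $z=u/2$. Full symmetrization in (5.3) replaces $\mu$ by
$$\tfrac23\big(b(\xi_1)+b(\xi_2)+b(\xi_3)\big),$$
which is $O(\min(|\xi_1|,|\xi_2|,|\xi_3|,N))$. We may now assume both $N/2\le N_3\le2N$ and $N_1\le N_2$. Then $N/2\le|\xi_3|<4N_2$, so Case 3 does not occur. Cases 1 and 2 give (5.1). ∎

## 6. Stability

For $0<\varepsilon<1$, let $N_\varepsilon$ be a dyadic number such that $N^{-1}\sqrt{\log2N}\le\varepsilon$ for all $N\ge N_\varepsilon$. If $|J|\sqrt{\log2M}\le\varepsilon$, then
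$$T_N\sqrt{\log2N}\le2\varepsilon\qquad\text{for }N_\varepsilon\le N\le M. \tag{6.1}$$

We first upgrade Proposition 4.1(1) to a square-summable bound for frequencies up to $M$.

**Lemma 6.1.** There is $c_1>0$ with the following property. If $M$ is dyadic, $|J|\sqrt{\log2M}\le c_1$ and $\gamma_N=\min(N,M)$, then $\|\gamma\beta(u)\|_{\ell^2}\lesssim1$, uniformly in $M$.

*Proof.* The quantity $Y=\|\gamma\beta(u)\|_{\ell^2}$ is finite by Proposition 4.1(1). Suppose that $|J|\sqrt{\log2M}\le\varepsilon$.

For $N<N_\varepsilon$ and for $N>M$, use $\alpha_N(u)\le R/N$. For the other $N$, use (5.1), (4.2) and (6.1). Proposition 4.1(3) and (4.3) then give
$$Y^2\lesssim\|\gamma\alpha(u)\|_{\ell^2}^2\lesssim N_\varepsilon+\|u(t_0)\|_E^2+\varepsilon Y^2,$$
with constants independent of $\varepsilon$ and $M$. Fix $\varepsilon$ small enough to absorb the last term, and put $c_1=\varepsilon$. ∎

**Proposition 6.2.** For every compact interval $J$, all $t,t_0\in J$ and every dyadic $M$,
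$$\|w(t)\|\le C\exp\Big(C|t-t_0|\sqrt{\log2M}\Big)\Big(\|w(t_0)\|+\frac1M\Big). \tag{6.2}$$

*Proof.* First assume $|J|\sqrt{\log2M}\le c$, where $c\le\min(c_1,\varepsilon)$ and $\varepsilon$ is a new small parameter. Let $Z=\|\beta(w)\|_{\ell^2}$. This is finite, and $\sup_J\|w\|\le Z$. We estimate $\alpha_N(w)$ in three ranges.

*Middle frequencies.* Lemma 6.1, applied to $u$ and $v$, and (4.3) give
$$\sum_{N\le M}N^2\tilde\beta_N(z)^2\lesssim1,$$
with a constant independent of $\varepsilon$. By (5.2), (6.1) and Cauchy–Schwarz in $N$,
$$\sum_{N_\varepsilon\le N\le M}\alpha_N(w)^2\lesssim\|w(t_0)\|^2+\varepsilon Z^2 .$$

*Low frequencies.* By (4.1) and (2.3), $\alpha_N(w)\le\|w_N(t_0)\|+C|J|N^{3/2}Z$. Hence
$$\sum_{N<N_\varepsilon}\alpha_N(w)^2\lesssim\|w(t_0)\|^2+c^2N_\varepsilon^3Z^2 .$$

*High frequencies.* Since $\alpha_N(w)\le2R/N$, we have $\sum_{N>M}\alpha_N(w)^2\lesssim M^{-2}$.

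Proposition 4.1(4) now gives
$$Z^2\lesssim\|w(t_0)\|^2+M^{-2}+(\varepsilon+c^2N_\varepsilon^3)Z^2 .$$
Choose first $\varepsilon$ and then $c$ small, independently of $M$. We obtain
$$\sup_J\|w\|+M^{-1}\le C_0\big(\|w(t_0)\|+M^{-1}\big).$$

For general $J$, divide the interval between $t_0$ and $t$ into at most $1+c^{-1}|t-t_0|\sqrt{\log2M}$ intervals of the permitted length. Iterating the last inequality proves (6.2). ∎

## 7. Proof of the Theorem

### Uniqueness

Suppose that two weak solutions agree at a time $t_0$. For fixed $t$, the right side of (6.2) tends to $0$ as $M\to\infty$. So they agree on their whole common interval of definition. Once (a) is proved, this gives (b).

### Existence and conservation laws

Let $u^n=\Pi_nu^n$ solve the finite-dimensional system
$$\partial_tu^n+\partial_x^3u^n-\partial_x^{-1}\partial_y^2u^n+\tfrac12\Pi_n\partial_x\big((u^n)^2\big)=0,\qquad u^n(0)=\Pi_nu_0 .$$
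It conserves mass. It has the form $\partial_tu^n=\Pi_n\partial_xH'(u^n)$ with $\Pi_n\partial_x$ skew-adjoint, so it also conserves $H$. By (2.2) and Young's inequality (compare [4]),
$$\|f\|_E^2\le4H(f)+C\|f\|^6 .$$
Thus $u^n$ is global and is bounded in $E$ by a constant depending only on $\lambda$ and $\|u_0\|_E$.

Each Fourier coefficient of $u^n$ is Lipschitz in time, uniformly in $n$. Also $\|(1-\Pi_j)u^n(t)\|\lesssim1/j$. By Arzelà–Ascoli, a subsequence converges in $C([-T,T];L^2)$ for every $T$. The limit $u$ lies in $L^\infty(\mathbb R;E)$, is a weak solution with $u(0)=u_0$, and conserves mass.

For each $t$, the subsequence converges weakly in $E$ and, by (2.2), strongly in $L^3$. Hence $H(u(t))\le H(u_0)$ for all $t\in\mathbb R$.

Now repeat the construction with data $u(t_1)$ at an arbitrary time $t_1$. By uniqueness it produces $u$ again, so $H(u_0)\le H(u(t_1))$. Therefore $H$ is conserved.

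### Stability and continuity

Solutions whose data lie in a ball of $E$ are uniformly bounded in $E$ for all time. To prove (d), apply (6.2) with a dyadic $M$ satisfying $1+1/d\le M<2+2/d$.

Next let $u_0^{(j)}\to u_0$ in $E$ and $t_j\to t$. Let $u^{(j)}$ be the corresponding solutions. By (d) and $u\in C(\mathbb R;L^2)$, we have $u^{(j)}(t_j)\to u(t)$ in $L^2$. The sequence is bounded in $E$, so it also converges weakly in $E$ and strongly in $L^3$. Moreover,
$$H\big(u^{(j)}(t_j)\big)=H\big(u_0^{(j)}\big)\to H(u_0)=H(u(t)).$$
So the $E$ norms converge, and $u^{(j)}(t_j)\to u(t)$ strongly in $E$.

Thus $(t,u_0)\mapsto u(t)$ is continuous from $\mathbb R\times E$ to $E$. This completes (a), and (c) follows by compactness of $[-T,T]$.

### Persistence of regularity

Let $s>1$. Proposition 4.1(1)–(3) and (5.1) hold for the approximations $u^n$, uniformly in $n$. Indeed, $\Pi_n$ can only decrease the norm of the right side of (2.5), and it disappears from (5.3) because $u^n=\Pi_nu^n$.

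Fix $T>0$ and put
$$X=2+\sup_{|t|\le T}\||D_x|^su^n(t)\|<\infty .$$
As in Brezis–Gallouet [2], split the sum in (4.2) at $K\sim X^{1/(s-1)}$. For $J\subset[-T,T]$ this gives
$$B_N(u^n)\lesssim\min\big(\sqrt{\log2N},\sqrt{\log X}\big).$$
If $|J|\sqrt{\log X}\le\varepsilon$, it follows that $T_NB_N(u^n)\lesssim\varepsilon$ for all $N\ge N_\varepsilon$.

Take $\gamma_N=N^s$ and $Y=\|\gamma\beta(u^n)\|_{\ell^2}$. This is finite because $u^n$ has finite spectrum. Proposition 4.1(3), (5.1) and (4.3) give
$$Y^2\lesssim N_\varepsilon^{2s}+\||D_x|^su^n(t_0)\|^2+\varepsilon Y^2\qquad(t_0\in J).$$
Fixing $\varepsilon$ small, we obtain
$$\sum_NN^{2s}\sup_{t\in J}\|u_N^n(t)\|^2\lesssim1+\||D_x|^su^n(t_0)\|^2 . \tag{7.1}$$

Iterate (7.1) over $O(1+T\sqrt{\log X})$ intervals, starting from $t=0$. This gives
$$\log X\le\log\big(2+\||D_x|^su_0\|\big)+C\big(1+T\sqrt{\log X}\big),$$
and hence $X\le C(2+\||D_x|^su_0\|)^2e^{CT^2}$, uniformly in $n$. The bound in (e) follows on passing to the limit.

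The number of intervals is now bounded uniformly in $n$. So (7.1) and Fatou's lemma give
$$\sum_NN^{2s}\sup_{|t|\le T}\|u_N(t)\|^2<\infty .$$
Hence $\sum_N|D_x|^su_N$ converges in $C([-T,T];L^2)$, which completes (e). ∎
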